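\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\T{\mathbb T}
\def\RP{\R\mathrm P^2}
\def\cE{\mathcal E}
\def\cO{\mathcal O}
\def\cG{\mathcal G}
\def\dimH{\dim_{\mathrm H}}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Geometry of plane sections\\ of typical triply periodic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
S.P.Novikov conjectured that the plane directions giving chaotic sections of the level
surfaces of a triply periodic function form, when they exist, a set of Hausdorff dimension
strictly between $1$ and $2$. We show that for a typical smooth function, with levels of any
genus, this dimension is at most $2-\delta$, and that for each regular level surface of such
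a function it is at most $1-\delta$. Here $\delta>0$ is an absolute constant, and the
exceptional functions have infinite codimension. We also obtain the lower bound $1+\delta$,
and hence the whole conjecture, for almost every function in an open dense set.
\end{abstract}

\section{Introduction}

The motion of electrons in a metal under a strong magnetic field led
S.P.Novikov~\cite{Nov82} to ask how unbounded plane sections of a triply periodic surface
behave. By the work of A.Zorich~\cite{Zor84} and I.Dynnikov~\cite{Dyn97,Dyn99}, for an open
dense set of plane directions they stay in straight strips. Other directions can be chaotic.
Novikov conjectured~\cite{MN} that the directions that are chaotic for some level of a
function have Hausdorff dimension between $1$ and $2$, and that those of a single generic
surface have dimension less than $1$. For generic functions even the zero measure
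statement has remained open, see~\cite{DMN}.

R.De~Leo and I.Dynnikov~\cite{DD} proved the zero measure statement for the skew polyhedron
$\{4,6\,|\,4\}$, whose chaotic directions lie in four copies of the Rauzy, or
Levitt--Yoccoz, gasket. The dimension of this gasket was then shown to be less than
$2$~\cite{AHS}, greater than $1$~\cite{GM}, and equal to the affinity
exponent~\cite{Jur,JLPX}; its value is $1.6853\ldots$~\cite{DeL26}. The other case that has been
studied in depth is that of centrally symmetric surfaces of genus three~\cite{PR}, for which
a zero measure theorem is announced in~\cite{DHMPS}. These results rely on
renormalization algorithms special to the family considered.

In this paper we treat typical functions, with no restriction on the genus.
Theorem~\ref{upper} gives both of the conjectured upper bounds. Its proof uses no
renormalization: we fix the direction, move four saddles, and count the bounded components of
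the sections. Theorem~\ref{lower} gives the lower bound, by an analysis of the boundaries of
stability zones.

We do not prove the conjecture for every function, which is how it is stated in~\cite{DD}.
In particular, functions with a prescribed symmetry, such as even ones, are not typical, so
the special cases above are not contained in our theorems.

\section{Stability zones and chaotic directions}

Let $f$ be a smooth function on $\T^3=\R^3/\Z^3$, let $c$ be a regular value, and put
$M=M_c=\{f=c\}$. We represent a direction $H\in\RP$ by a unit covector and call
$h(x)=\langle H,x\rangle$ the \emph{height}. The sections of the lift of $M$ by the planes
$h=\mathrm{const}$ project to the leaves of the form $\omega=dh|_M$. The direction is
\emph{totally irrational} if it lies on no rational line of $\RP$. We use the classification
given in~\cite[\S2]{DD}, which for totally irrational $H$ reads as follows.

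\begin{description}
\item[Trivial case.] All components of all sections are compact.
\item[Integrable case.] There are open leaves, and every minimal component has genus one.
Capped by plane discs, these components are tori with the same non-zero homology class up to
sign. Its projective class $\ell$ is called the soul.
\item[Chaotic case.] Some minimal component has genus at least three.
\end{description}

For other directions we need only one property: a foliation is not chaotic if closed leaves
null homologous in $\T^3$ cut $M$ into parts of genus at most one.
Let $\cE(M)$ be the set of chaotic directions of $M$, and $\cE(f)$ the union of $\cE(M_c)$ over
regular values~$c$. The \emph{stability zone} $\mathcal D_\ell$ of $f$ consists of the
directions for which some level is integrable with soul $\ell$.

The next statement is due to Dynnikov~\cite{Dyn99}. We take it from
\cite[Propositions 2, 3 and the remarks after them]{DD}; for the meaning of genericity there,
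see~\cite[\S2]{DMN}. It is not used in the proof of Theorem~\ref{upper}.

\begin{prop}\label{dyn}
There is an open dense set $\cO\subset C^\infty(\T^3)$ such that for $f\in\cO$:
\begin{itemize}
\item there are continuous functions $e_1\le e_2$ on $\RP$ such that the sections of $M_c$ are
trivial exactly when $c\notin[e_1(H),e_2(H)]$, and they are integrable for all $c$ in this
interval if $e_1(H)<e_2(H)$;
\item the zones are closed, the union of their interiors is dense, and two zones have at
most countably many common points;
\item a direction is chaotic for some level exactly when it lies in no zone.
\end{itemize}
\end{prop}

\begin{conjecture}[\cite{MN,DD}]
If $\cE(f)\ne\varnothing$, then $1<\dimH\cE(f)<2$.
\end{conjecture}

We say that \emph{almost every} smooth function on a torus has a property if it holds almost
surely for every random Fourier series that converges in $C^\infty$ and has independent real
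coefficients with absolutely continuous laws. Such a series can be concentrated in any open
set. A \emph{typical} function has a property if almost every function has it and it also
holds on a residual set. Both notions are preserved by countable intersections and by adding
a fixed function.

\section{Chaotic directions of a typical function}

\begin{theorem}\label{upper}
There is an absolute constant $\delta>0$ such that, for any $d\ge0$, a typical
$f\in C^\infty(\T^3\times\T^d)$ has the following property. For every $\theta\in\T^d$ and every
regular value $c$ of $f_\theta=f(\cdot,\theta)$,
$$\dimH\cE(f_\theta)\le2-\delta,\qquad \dimH\cE(\{f_\theta=c\})\le1-\delta.$$
\end{theorem}

The case $d=0$ is the upper bound in the conjecture for a typical function. The case of
arbitrary $d$ is what we mean by saying that the exceptions have infinite codimension.
The proof is based on five lemmas, of which Lemma~\ref{necks} is the main one.

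\subsection{Cylinders and heights}

Call a triple $(f,H,c)$ \emph{nondegenerate} if $c$ is a regular value and the zeros
$p_1,\dots,p_k$ of $\omega$ are Morse saddles and centers. The heights $y_1,\dots,y_k$ of
chosen lifts of the zeros depend smoothly on the triple. A \emph{relation} is a vector
$m\in\Z^k$ with $\sum m_jy_j\in\langle H,\Z^3\rangle$, and the \emph{rank} of the triple is the
rank of the group of relations. A saddle connection between two different saddles is called a
\emph{link}. It gives the relation $y_i-y_j\in\langle H,\Z^3\rangle$.

The compact regular components of the sections form in $M$ finitely many maximal annuli, or
\emph{cylinders}; a torus filled by such leaves counts as one cylinder. The number of
cylinders is locally bounded. Modulo $\langle H,\Z^3\rangle$, the height of a cylinder is the
difference of the heights of zeros at its two ends. Let $n_-$ be the total height of the
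cylinders whose leaves have $\{f<c\}$ immediately inside them, and $n_+$ that of the others.
A saddle is \emph{free} if it lies in the closure of no cylinder.

Cutting $M$ along one leaf of each cylinder divides it into \emph{pieces}. The triple is
\emph{irreducible} if some piece has genus at least three. Thus chaotic triples with totally
irrational $H$ are irreducible, and every chaotic triple has a piece of genus at least two.
Since the cutting leaves survive perturbations, a nondegenerate limit of irreducible triples
is irreducible.

The first lemma is Dynnikov's formula for the average Euler characteristic~\cite{Dyn99}.

\begin{lemma}\label{euler}
We have $n_--n_+=\sum\pm y_j+\langle H,\lambda\rangle$, where the signs and $\lambda\in\Z^3$
are the same for all nearby triples. If $\{f<c\}$ is enlarged near a saddle so that the height
of the saddle changes by $\pm r$, $r>0$, then $n_--n_+$ decreases by $r$.
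\end{lemma}

\begin{proof}
Intersect $\{f<c\}$ with a horizontal disc of radius $R$, and average the Euler
characteristic over the center of the disc in $\T^3$. The boundary circle meets the surface
$O(R)$ times on average, so the result is $\pi R^2(n_--n_+)+o(R^2)$.
Let $\gamma\subset M$ be the preimage under the Gauss map of a generic meridian from $-H$ to
$H$. By Morse theory for a linear function on the disc, the same Euler characteristic is, up
to boundary terms, the intersection number of the disc with the lift of $\gamma$. Hence
$n_--n_+=\int_\gamma\omega$. The endpoints of $\gamma$ are the $p_j$, and a perturbation changes
$\gamma$ by an isotopy. Finally, the enlargement attaches $1$-handles to the sections, with
density $r$.
\end{proof}

\begin{lemma}\label{free}
A nondegenerate triple with a piece of genus at least two has positive rank. An irreducible
triple of rank at most one has no links and has at least four free saddles.
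\end{lemma}

\begin{proof}
Let $\Gamma$ run over the components of the graph of saddles and saddle connections in a piece
of genus $g\ge2$. Suppose that $\Gamma$ has $s(\Gamma)$ saddles and that $b(\Gamma)$ cylinder ends lie on it.
The piece contains no centers, so the Poincar\'e--Hopf formula gives
\begin{equation}\label{ph}
\sum_\Gamma\bigl(s(\Gamma)-b(\Gamma)\bigr)=2g-2.
\end{equation}
If there are no links, at least $2g-2$ saddles are therefore free. Comparing
Lemma~\ref{euler} with the sum of the signed heights of the cylinders gives a relation in
which every free saddle has coefficient $\pm1$. This proves the first claim. If the rank is at
most one and there is a link, then all links join the same two saddles, which contribute at
most $2$ to~\eqref{ph}. For $g\ge3$ a third saddle is then free, and we get a second
independent relation, a contradiction.
\end{proof}

Near a nondegenerate triple we use the following \emph{model}. Choose small disjoint balls
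$B_j$ around the $p_j$ and functions $\varphi_j\ge0$ supported in $B_j$ and equal to $1$ near
$p_j$. Consider the surfaces $f-\sum t_j\varphi_j=c$, for small $t_j$, with variable $H$. Then
$z=(H,y)$ is a system of coordinates on this family.

The foliation of any nearby triple is isomorphic to that of the model with the same $(H,y)$.
Indeed, identify the two surfaces so that the zeros match. The two forms $\omega_0,\omega_1$ then differ by
$du$, where $u$ vanishes to second order at the zeros. Put $\omega_t=\omega_0+t\,du$. The flow of
the Lipschitz field $-u\,\omega_t^\sharp/|\omega_t|^2$ carries $\omega_0$ to $\omega_1$, as in
Moser's trick.

\begin{lemma}\label{holder}
In the model, $|n_\pm(z)-n_\pm(z')|=O(|z-z'|^{1/2})$.
\end{lemma}

\begin{proof}
Identify the surfaces with $M$ smoothly in $z$, and let $|z-z'|$ be a small constant times
$\eps^2$. Remove from a cylinder at $z$ its two end annuli of height $\eps$, and let $A$ be the
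remainder. As $|\omega_z|\le1$, a disc of radius $\eps$ centered in $A$ lies in the cylinder.
So $|\omega_z|\ge\mathrm{const}\cdot\eps$ on $A$. Moreover, $M$ is covered by $O(\eps^{-2})$ discs
of radius $\eps/2$, so any two points of $A$ are joined in the cylinder by a path of length
$O(1/\eps)$.

Both forms are exact on the cylinder. By these two estimates their primitives can be chosen
to differ by less than $\eps$ on $A$, and both increase along the gradient lines of $\omega_z$
in $A$. Hence $A$ contains closed leaves of $\omega_{z'}$, of the same type, whose total height is at
least that of $A$ minus $2\eps$. Summing over cylinders gives
$n_\pm(z')\ge n_\pm(z)-O(\eps)$.
\end{proof}

\subsection{Moving four saddles}\label{four}

Let $V$ be either $\RP$ or a rational line. Call $H\in V$ \emph{generic in $V$} if it lies in no
smaller rational subspace. Take an irreducible triple of rank at most one whose direction is
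generic in $V$, and consider its model with $H$ restricted to $V$.

By Lemma~\ref{free}, every saddle connection joins a saddle to itself. Its class in $\Z^3$ is
annihilated by all of $V$, so it persists in the model. Therefore all cylinders persist, and
their heights are linear in $(H,y)$. We call them \emph{old}. Let $p_1,\dots,p_4$ be free
saddles, and take $B_1,\dots,B_4$ disjoint from the old cylinders. Subtracting the heights of
the old cylinders from $n_\pm$, we get functions $\nu_\pm\ge0$. By Lemma~\ref{euler} the
function $F=\nu_--\nu_+$ is linear in $(H,y)$.

Now fix $H$ and $y_5,\dots,y_k$, and put $r_j=\pm y_j$ for $j\le4$. The signs are chosen so that
the region $N_r=\{f-\sum t_j\varphi_j<c\}$ grows with each $r_j$. Then
$$F=\mathrm{const}-r_1-r_2-r_3-r_4.$$

The next lemma may be viewed as a measured form of the fact, familiar from Tutte's theory of
matroids, that a graph cannot have four edges any two of which form a spanning tree.

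\begin{lemma}\label{necks}
The function $\nu_-$ is $1$-Lipschitz in each $r_j$. There is an absolute $\kappa>0$ with the
following property. If $F(r^0)=0$ and the cube $|r-r^0|_\infty\le3s$ lies in the model, then the
cube contains a point $r$ with $F(r)=0$ and $\nu_-(r)\ge\kappa s$.
\end{lemma}

\begin{proof}
We count objects lying in the planes $h=t$ modulo $\Z^3$ and with the weight $dt$, and we ignore
countably many planes. A \emph{cluster} at $r$ is a bounded component of a section of $N_r$
whose outer boundary is not in an old cylinder. The clusters at $r$ have total mass $\nu_-(r)$.

When $r_j$ grows, a section changes only inside the lifts of $B_j$. In each lift it changes by an
isotopy, except when the saddle crosses the plane. At that moment a $1$-handle is attached,
which we call a \emph{neck of type $j$}. The necks that open while $r_j$ grows by $x$ have mass
$x$. No component of the section is born and no component of its complement disappears. So
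$\nu_-$ does not increase and $\nu_+$ does not decrease. Since $\nu_--\nu_+=F$, both are
$1$-Lipschitz in $r_j$.

Suppose that there is no $\kappa$, and take a sequence of counterexamples with $\kappa\to0$.
Rescale parameters and masses so that $r^0=0$ and $s=1$. Let $\mathbf e_j$ be the coordinate
vectors. We use the four points
$$o=(-\tfrac14,-\tfrac14,-\tfrac14,-\tfrac14),\qquad o_i=o+\tfrac17\mathbf e_i\quad(i=2,3,4),$$
where $F(o)=1$ and $F(o_i)=6/7$.

Let $r$ be one of them and $\eta=F(r)$. For a cluster $K$ at $r$, let $x_j(K)$ be the least
$x\ge0$ such that a neck of type $j$ opening at $r_j+x$ joins $K$ to another component. We
truncate $x_j$ at $2$. Passing to a subsequence, the distribution of $(x_1,\dots,x_4)$ converges
weakly to a measure $\mu_r$ on $[0,2]^4$. It has three properties.

(a) Its mass is $\eta$, because $\eta\le\nu_-(r)\le\nu_-(r+\eta\mathbf e_1)+\eta\le\kappa+\eta$.

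(b) We have $\mu_r\{x_j<x\}\le2x$ for $x\le2$, because a neck touches at most two clusters.

(c) Almost everywhere $\sum x_j\le\eta$. Indeed, let $b_j\ge0$ and $\sum b_j=\eta$. A cluster with
$x_j>b_j$ for all $j$ grows into a cluster at $r+b$ without merging with any other component.
Such clusters thus have mass at most $\nu_-(r+b)\le\kappa$. So $\mu_r$ vanishes on each open
orthant $\{x>b\}$. Countably many of these cover $\{\sum x_j>\eta\}$, apart from the faces
$x_j=0$, which are null by (b).

By (a) and (b),
$$\int x_j\,d\mu_r=\int_0^2\mu_r\{x_j\ge x\}\,dx\ge\int_0^{\eta/2}(\eta-2x)\,dx=\frac{\eta^2}4.$$
By (a) and (c) the sum of these four integrals is at most $\eta^2$. So equality holds
throughout: $\sum x_j=\eta$ almost everywhere, and each $x_j$ is uniformly distributed on
$[0,\eta/2]$.

At $r=o$ the set $\{0.45<x_1\le1/2\}$ therefore has positive measure, and $x_2+x_3+x_4\ge1/2$ on
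it. Hence $\mu_o\{x_1>0.45,\ x_i>1/7\}>0$ for some $i\in\{2,3,4\}$. A cluster at $o$ with
$x_i>1/7$ grows into a cluster at $o_i$ without merging, and its $x_1$ does not decrease. It
follows that $\mu_{o_i}\{x_1\ge0.45\}>0$. But $x_1\le3/7<0.45$ almost everywhere for
$\mu_{o_i}$, a contradiction.
\end{proof}

\subsection{Dimension of $\cE$}

Call a set of nondegenerate triples with $H\in V$ \emph{$\sigma$-thin} if it is covered by
countably many sets of the following form: the triples in a small closed neighborhood for
which $(H,y)\in B$, where $B\subset V\times\R^k$ is compact and has upper box dimension at most
$\dim V+k-\sigma$. Clearly the triples of rank at least $m$ form an $m$-thin set.

\begin{prop}\label{thin}
For an absolute $\delta\in(0,1)$, the irreducible triples with $H$ generic in $V$ form a
$(1+\delta)$-thin set.
\end{prop}

\begin{proof}
We may assume that the rank is at most one and that the number of cylinders is a given integer.
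By the Lindel\"of property it suffices to work near one such triple, as in \S\ref{four}. The
triples in question then have only old cylinders. So they satisfy $(H,y)\in B$, where
$B=\{\nu_-=\nu_+=0\}$. By Lemma~\ref{holder} this is a closed subset of the smooth hypersurface
$Z=\{F=0\}$, and its $\eps^2$-neighborhood in $Z$ lies in $\{\nu_-\le C\eps\}$ for some $C$.

Fix $H,y_5,\dots,y_k$, and use $r_2,r_3,r_4$ as coordinates on the corresponding slice of $Z$.
By Lemma~\ref{necks} there is an absolute integer $m$ such that, if a cube of side
$s\ge C'\eps$ is divided into $m^3$ equal cubes, then $\nu_->C\eps$ on one of them. Iterating,
we see that $\{\nu_-\le C\eps\}$ has measure $O(\eps^{2\delta})$ in the slice, where
$m^{-2\delta}=1-m^{-3}$. By Fubini's theorem the $\eps^2$-neighborhood of $B$ in $Z$ has measure
$O(\eps^{2\delta})$. So $B$ has upper box dimension at most $\dim Z-\delta$.
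\end{proof}

\begin{lemma}\label{transfer}
Let $X$ be $\sigma$-thin, with $\sigma\le\dim V+1$. For a typical $f\in C^\infty(\T^3\times\T^d)$
and all $\theta$, the set of $H$ such that $(f_\theta,H,c)\in X$ for some $c$ has dimension at most
$\dim V+1-\sigma$. If $\sigma\le\dim V$, then for each fixed $c$ the set of such $H$ has
dimension at most $\dim V-\sigma$.
\end{lemma}

\begin{proof}
We may assume that $X$ is one set of the cover. Let $X_N(f)$ consist of the tuples
$(\theta,H_1,c_1,\dots,H_N,c_N)$ with distinct $H_i$ and all $(f_\theta,H_i,c_i)\in X$.
Distinct directions are tangent to the level surfaces at distinct points. Adding a small
function $g$ to $f_\theta$ changes $y_j$, to first order, by $\pm g(p_j)/|\nabla f_\theta(p_j)|$.
So, locally, finitely many Fourier coefficients of $f$ vary all $Nk$ heights independently.

Fix the other coefficients. In the space of the chosen coefficients and the tuples, our
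condition defines the preimage of $B^N$ under a submersion. The slicing
inequality~\cite[Theorem 7.7]{Mat} and Fubini's theorem give, for almost every $f$,
$$\dimH X_N(f)\le d+N(\dim V+1-\sigma).$$
The part of $X_N(f)$ where the $H_i$ are at least $1/n$ apart is compact and upper
semicontinuous in $f$. A strict upper bound on its Hausdorff content is thus an open condition,
and so the displayed bound also holds on a residual set.

Suppose that, for some $\theta$, the compact set of directions in the statement has dimension
greater than $s>0$. It carries a Frostman measure of exponent $s$. The $N$-th power of this
measure has exponent $Ns$ and is carried by a projection of $X_N(f)$. Hence
$Ns\le d+N(\dim V+1-\sigma)$, and we let $N\to\infty$. For the second claim take
$c_1=\dots=c_N$, which replaces the bound by $d+1+N(\dim V-\sigma)$.
\end{proof}

It remains to deal with degenerate zeros of $\omega$. Such a zero is a \emph{fold} if
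$h=\mathrm{const}\pm(u^3+v^2)$ in suitable coordinates on $M$. Surround a fold by a small
rectangle with two sides on leaves and two sides transverse to them. For all nearby
foliations, a regular leaf entering through one transverse side exits through the other at the
same height, and the remaining regular leaves in the rectangle are closed. Adding to $f$ a
small function $g$, linear near the fold and cut off inside the rectangle, removes the zero. So
folds can be removed without changing the type (trivial, integrable or chaotic) of any nearby
triple. We can take $g$ from a fixed countable set $\cG$, dense among the functions supported in
each finite union of rational balls.

\begin{proof}[Proof of Theorem~\ref{upper}]
At a regular point $x$ of $f_\theta$, the condition that the tangency of the level surface with
its tangent plane is neither Morse nor a fold has codimension two in the $3$-jet. Together
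with $f_\theta(x)=c$ it has codimension three. Repeat the proof of Lemma~\ref{transfer} with
$x\in\T^3$ in place of $H$ and the jet in place of $y$. For a typical $f$ and all $\theta$, such
points form a set of dimension at most $1$, and of dimension $0$ on each regular level. The
same bounds hold for their normal directions.

Any other chaotic triple becomes a nondegenerate chaotic triple of $f+g$ for some $g\in\cG$.
Since we may assume all $f+g$ to be typical, it is enough to consider nondegenerate triples.
For totally irrational $H$ they are irreducible, and Proposition~\ref{thin} and
Lemma~\ref{transfer} give the bounds $2-\delta$ and $1-\delta$. For $H$ on a rational line $V$
they are $1$-thin by Lemma~\ref{free}. So each of the countably many rational lines contributes
dimension at most $1$ to $\cE(f_\theta)$, and dimension $0$ for each level.
\end{proof}

Admitting critical levels does not change the bound on $\cE(f)$ for $d=0$. A typical $f$ is then
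a Morse function. Unless the plane is tangent to the cone at a critical point, some $g\in\cG$
pulls the two nappes apart without affecting the open leaves. Theorem~\ref{upper} for $f+g$
then shows that critical levels contribute dimension at most $1$. In particular, the stability
zones of a typical $f\in\cO$ have full measure.

\section{Boundaries of stability zones}

\begin{theorem}\label{lower}
There is an absolute constant $\delta>0$ such that, for almost every $f\in\cO$, either
$\cE(f)$ is empty or $\dimH\cE(f)\ge1+\delta$.
\end{theorem}

Together with Theorem~\ref{upper}, this proves the conjecture for almost every $f\in\cO$. We do
not know whether the lower bound also holds on a residual set.

Two features of the boundary of a zone are known: two cylinders of opposite types
collapse there, and infinitely many other zones are attached to it~\cite{Dyn99,DMN}. We make this
picture quantitative and iterate it.

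For $\beta,a>0$ define a map $T(\alpha,\beta,a,p,q)$ of two copies $C_\pm$ of $\R/\beta\Z$ as
follows. First exchange by translation the \emph{slit} $[0,a)\subset C_+$ with
$[0,a)\subset C_-$, and the slit $[p,p+a)\subset C_+$ with $[q,q+a)\subset C_-$. Then rotate $C_\pm$ by
$\pm\alpha$. The two slits on each circle are required to be disjoint.

\begin{lemma}\label{boundary}
For almost every $f\in\cO$ with $\cE(f)\ne\varnothing$ there is, after a removal of folds, a
nondegenerate triple $(f,H_1,c_1)$ near which the following holds. There are independent vectors
$v,w,u\in\Z^3$ and linear functions $a,b,p$ of $(H,y)$, independent as functions of $y$, such that:
\begin{itemize}
\item at the given triple, $a=b=0$, $\partial(a-b)/\partial c\ne0$, and $a,b$ have independent
differentials in $(H,c)$;
\item wherever $a=b>0$, the foliation of a subsurface of genus three has, apart from collars of closed
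leaves along its boundary, a cross-section with return map
$T(\langle H,v\rangle,\langle H,w\rangle,a,p,p+\langle H,u\rangle)$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Choice of the direction.}
Let $U\subset\RP$ be an open disc not contained in one zone. By Proposition~\ref{dyn} it meets the
interiors of two zones. Almost every segment joining these interiors avoids all points common
to two zones. By Sierpi\'nski's theorem a segment is not a disjoint union of countably many,
and at least two, non-empty closed sets. So such a segment contains uncountably many chaotic
directions. Consequently the chaotic directions in $U$ cannot be covered by countably many
smooth curves.

By Thom's transversality theorem, the directions with a degenerate tangency other than a fold
do lie on countably many smooth curves. Since $e_1$ is continuous, we can thus find
$H_0\in\cE(f)$ whose level $c_0$ is regular and has only Morse tangencies and folds. We remove the folds and
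work near $(H_0,c_0)$.

A small disc around $H_0$ contains interior points of a zone $\mathcal D_\ell$ and an open set
outside it. So it meets $\partial\mathcal D_\ell$ in a set of dimension at least $1$. By the first
paragraph, each point of this set is a limit of totally irrational chaotic directions. Hence
$e_1=e_2$ there, and the triple at this level is irreducible. By Proposition~\ref{thin} and
Lemma~\ref{transfer}, the irreducible directions on rational lines and the directions having a
triple of rank at least three form a set of dimension less than $1$. We can therefore choose a
totally irrational $H_1\in\partial\mathcal D_\ell$ such that the triple at the level
$c_1=e_1(H_1)=e_2(H_1)$ is irreducible and has rank at most two. It is integrable because the zone
is closed.

\emph{The piece.}
Let $\Sigma$ be a piece of genus $g\ge3$. Its minimal components are tori. So it has no saddle
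with four infinite separatrices, and a graph $\Gamma$ with a single saddle contributes at most $0$
to~\eqref{ph}. As the rank is at most two, the other graphs are one pair of saddles, one
triple of saddles, or two pairs. Hence there are two pairs, each with $b(\Gamma)=0$, and $g=3$.

Suppose that a pair has $e$ saddle connections, and so $8-2e$ infinite separatrices. Since the
minimal components are tori, each boundary circle of a regular neighborhood of $\Gamma$ is crossed by exactly
two of these. The neighborhood thus has $4-e$ boundary circles and Euler
characteristic $2-e$. It is either a one-holed torus or an annulus.

In the annulus case $\Gamma$ is a bigon, since a loop would bound a cylinder. It lifts to a closed
plane curve with all four infinite separatrices outside. Suppose that $\{f<c_1\}$ lies immediately
inside it. Decreasing $c$ closes both necks, moves the two saddles in opposite vertical
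directions, and opens the bigon into a cylinder. If $\{f>c_1\}$ lies inside, increasing $c$ does
the same.

A capped subsurface with non-zero class in $H_2(\T^3)$ must contain open leaves. Otherwise
$\omega\wedge\omega'$ would have zero integral over it for every constant form $\omega'$, and its class
would be parallel to $H_1$. But there are no open leaves at levels other than $c_1$. So $\Sigma$ is
null homologous and contains an even number of minimal tori. There are at most three, hence
exactly two, $S$ and $S'$, with opposite classes. For the same reason no change of $c$ can separate
$S$ from $S'$ by cylinders. It follows that both pairs are bigons joining $S$ to $S'$, and that they
open for opposite changes of $c$.

\emph{The return map.}
Let $-a$ and $-b$ be the heights of the two cylinders so opened, extended as linear functions of
$(H,y)$. They vary with $c$ in opposite senses. When $a>0$, the edges of the first bigon become two
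transverse arcs of measure $a$, and similarly for $b$. Cut along these arcs, collapse the collars, and
reglue each side to itself. This gives two tori with linear foliations, and the original
foliation is obtained by gluing them crosswise along two pairs of transverse slits.

Let $v,w$ be a basis of the lattice annihilated by $\ell$, with $\langle H_1,w\rangle>0$, and take a closed
transversal of class $w$ in each torus. The classes of the tori are opposite, so for a suitable sign
of $v$ the return maps are the rotations by $\pm\langle H,v\rangle$. Slide the slits along leaves
to the transversals. They remain disjoint for small $a,b$, because no link joins the two pairs. For
$a=b$ we obtain a map $T$ with $q-p=\langle H,u\rangle$, where $u$ is the class of a loop through
both bigons. The functions $a$ and $b$ involve the heights of different pairs, and $p$ involves one
height from each pair, so the three are independent.

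Each lift of $S$ or $S'$ meets each regular plane in one open leaf, and these leaves have the same
order in all planes. At one bigon the leaves of $S$ and $S'$ face each other across $\{f>c_1\}$, and at
the other across $\{f<c_1\}$. So the bigons join a given lift of $S$ to two different lifts of
$S'$, which means that $u$ is independent of $v,w$.

Finally, countably many neighborhoods of this kind suffice for all $f$. In each of them $(0,0)$ is a
regular value of $(a,b)$ as a function of $(H,c)$ for almost every $f$, by Sard's theorem.
\end{proof}

The next lemma describes the passage from the boundary of one zone to that of a smaller one.

\begin{lemma}\label{step}
Let $m/n$ be in lowest terms and put $\alpha^*=n\alpha-m\beta$. Suppose that $a<\alpha^*\le2a$, and
that $p$ and $q$ are at distance at least $20a$ from $(\beta/n)\Z$. Then $T(\alpha,\beta,a,p,q)$ induces,
on a set met by every orbit, the map
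$$T(q^*-p^*,\ \alpha^*,\ \alpha^*-a,\ -q^*,\ \beta^*-p^*),$$
provided the slits of the latter are disjoint. Here $\alpha^*,\beta^*$ are obtained from
$\alpha,\beta$ by a unimodular change, and $p^*-p$, $q^*-q$ are integer combinations of
$\alpha,\beta$. All coefficients are $O\bigl(n+n(|\alpha|+|p|+|q|)/\beta\bigr)$. They depend only on
$m/n$ and on the integer parts of $np/\beta$ and $nq/\beta$.
\end{lemma}

\begin{proof}
Choose $m'$ and $0\le n'<n$ with $mn'-nm'=1$, and put
$$\beta^*=n'\alpha-m'\beta=(\beta+n'\alpha^*)/n.$$
The rotation by $\pm\alpha$ induces on $[0,\beta^*)$ the rotation by $\pm\alpha^*$. Let $p^*$ and $q^*$
be the last points of this interval on the rotation orbits leading to $p\in C_+$ and $q\in C_-$.
They differ from the residues of $p,q$ modulo $\beta/n$ by at most $\alpha^*$, so they are at least
$9\alpha^*$ from the ends of the interval. Therefore $T$ induces $T(\alpha^*,\beta^*,a,p^*,q^*)$ on
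the two copies of the interval. We now drop the stars.

Points move upwards on $C_+$ and downwards on $C_-$, in steps of length $\alpha$. Let $A_\pm$ be the
arcs of $C_\pm$ from the first slit up to the second, and let $B_\pm$ be the other arcs. On reaching a
slit, an orbit lands once in the window $[0,\alpha)$ on $C_+$, or $[a-\alpha,a)$ on $C_-$, measured
from the lower end of the slit. Call its position modulo $\alpha$ its \emph{phase}.

If the phase is in $[0,a)$, the orbit changes circle and turns back. It passes between $A_+$ and
$A_-$, or between $B_+$ and $B_-$. If the phase is in $[a,\alpha)$, the orbit jumps over the slit and
passes between $A=A_+\cup A_-$ and $B=B_+\cup B_-$. In both cases the phase is preserved.

Travelling along $A_-$, $A_+$, $B_+$, $B_-$ adds to the phase $q$, $-p$, $p-\beta$, $\beta-q$,
respectively. Induce on the two windows at the second slit, regarded as two copies of
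$\R/\alpha\Z$ labelled $A$ and $B$. A round trip rotates $A$ by $q-p$ and $B$ by $p-q$. The copies are
exchanged on $[a,\alpha)$, and again on the translates of this interval by $-q$ in $A$ and by $\beta-p$
in $B$. This is the stated map.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lower}]
Work in a neighborhood given by Lemma~\ref{boundary}, and determine $c$ by $a=b$. Then $a$ and $p$
become smooth functions $a_0,p_0$ of $H$, and $\{a_0=0\}$ is a smooth curve. Let $Y$ be the set of
directions at which $a_0>0$ and the return map has no interval of periodic points.

By Lemma~\ref{transfer}, the directions that are not totally irrational or that have a triple of rank at
least two form a set of dimension at most $1$. Any other point of $Y$ has a piece of genus three
with no closed leaves outside the collars, and with no links by Lemma~\ref{free}. So it has a
minimal component of genus three and belongs to $\cE(f)$. By the slicing inequality it now suffices to
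prove that $\dimH(Y\cap L)\ge\delta$ for almost every line $L$ crossing $\{a_0=0\}$ transversally.

\emph{Diophantine estimates.}
For almost every $L$, its unit normal $\xi$ satisfies
$$|\langle\xi,\lambda\rangle|,\ |\xi\times\lambda|\ge\mathrm{const}\cdot|\lambda|^{-3}
\qquad(\lambda\in\Z^3\setminus0).$$
Fix such a line, and parametrize a short closed arc of it by arc length $\tau$. We claim that for almost
every $f$
\begin{equation}\label{dio}
a_0(\tau)+\langle H(\tau),\lambda\rangle=0\quad\Longrightarrow\quad
|jp_0(\tau)+\langle H(\tau),\mu\rangle|\ge\mathrm{const}\cdot Q^{-20}
\end{equation}
for all integer $\lambda$ and $(j,\mu)\ne0$, where $Q=|(\lambda,j,\mu)|_\infty$.

Indeed, locally, finitely many Fourier coefficients vary $a_0(\tau)$ and $p_0(\tau)$ independently.
Consider the set of these coefficients for which, at some $\tau$, the first expression vanishes and the
second is at most $\eta$ in modulus. If $j\ne0$, a net of mesh $\eta/Q$ in $\tau$ shows that this set has measure
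$O(Q\eta)$. If $j=0$, then $\tau$ is confined to at most two intervals of length $O(Q^3\eta)$, and the measure
is $O(Q^4\eta)$. There are $O(Q^6)$ vectors of norm $Q$, so the Borel--Cantelli lemma gives~\eqref{dio}.
By Fubini's theorem, for almost every $f$ these estimates hold on almost every line.

\emph{Nodes.}
Let $\Lambda$ be the group of functions on $L$ generated by $\langle H,v\rangle$, $\langle H,w\rangle$,
$\langle H,u\rangle$. Below $C$ denotes various absolute constants. We choose in turn a large $A_0$, a small
$\eps>0$ and a large $A$, all absolute. A \emph{node of size $Q$} is a point $\tau_0$ together with
functions $\alpha,\beta,a,p,q$ such that:
\begin{itemize}
\item $\alpha,\beta,q-p$ form a basis of $\Lambda$, while $a\in\pm a_0+\Lambda$ and $p\in\pm p_0+\Lambda$, with all
coefficients at most $Q$;
\item $a(\tau_0)=0$, $|\dot a(\tau_0)|\ge1/Q$ and $\beta(\tau_0)>0$;
\item if $|\tau-\tau_0|\le Q^{-A_0}$ and $a(\tau)>0$, then the original return map induces
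$T(\alpha,\beta,a,p,q)$ on a set met by every orbit.
\end{itemize}
The point where $L$ crosses $\{a_0=0\}$ is a node of any sufficiently large size. We take this size so
large that powers of it absorb all constants depending on $f$ and $L$.

Given a node, put $s=\alpha/\beta$ and $x=(s,p/\beta,q/\beta)$. By~\eqref{dio}, $\beta(\tau_0)\ge Q^{-C}$ and
\begin{equation}\label{dio2}
\mathrm{dist}\bigl(j\cdot x(\tau_0),\Z\bigr)\ge(Q|j|)^{-C}\qquad(j\in\Z^3\setminus0).
\end{equation}
For $|\tau-\tau_0|\le Q^{-A_0}$ we still have $\beta\ge Q^{-C}$, and $x,a,\beta$ have $C^2$-norms at most $Q^C$.
Also $|\dot s|\ge Q^{-C}$, because $\dot\alpha\beta-\alpha\dot\beta=\langle\xi,\lambda\rangle$ for a non-zero
integer vector $\lambda$ of norm at most $Q^C$.

\emph{Children of a node.}
Put $\rho=Q^{-A}$. Let $I$ be the interval of points at distance between $\rho$ and $2\rho$ from $\tau_0$, on
the side where $a>0$. On it $Q^{-2}\rho\le a\le Q^C\rho$. In the middle half of $I$ choose at least
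$\rho^{-\eps}/3$ points spaced by $\rho^{1+\eps}$, and let $\sigma$ be one of them. We construct a new node
near $\sigma$.

Put $N=\rho^{\eps-1}$ and $J=\rho^{-10\eps}$. For $|j|_\infty\le J$, inequality~\eqref{dio2} remains true at
$\sigma$ up to a factor $2$. By the Erd\H os--Tur\'an--Koksma inequality~\cite{KN}, the points
$nx(\sigma)$ with $N\le n<2N$ have discrepancy $O(1/J+(QJ)^C/N)=O(1/J)$ modulo $\Z^3$. So one of them lies within
$\rho^{3\eps}$ of $(0,\frac12,\frac12)$. This gives a fraction $m/n$ with $|s(\sigma)-m/n|\le\rho^{1+2\eps}$.

The vector $nx$ varies on $I$ by at most $Q^C\rho^\eps$. Hence, throughout $I$, the distances from $p$ and $q$ to
$(\beta/n)\Z$ are at least $\beta/(4n)\ge20a$. The bound $20a$ persists when $m/n$ is reduced to lowest terms,
which we now do. Since $|ns(\tau_0)-m|\le nQ^C\rho$, inequality~\eqref{dio2} shows that the reduced
denominator satisfies $n\ge\rho^{-3\eps}$.

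Put $\alpha^*=n\beta(s-m/n)$. The equation $\alpha^*=a$ says that $s-m/n=a/(n\beta)$, and the right-hand side is at most
$Q^C\rho^{1+3\eps}$. So it has a solution $\tau_1$ within $Q^C\rho^{1+2\eps}$ of $\sigma$. At $\tau_1$ the derivative
of $\alpha^*-a$ has modulus at least $nQ^{-C}-Q^C\ge1$.

The five functions given by Lemma~\ref{step} satisfy the first two conditions for a node at $\tau_1$ of size
$Q_1=\rho^{-2}$. To check the third, let $|\tau-\tau_1|\le Q_1^{-A_0}$ and $\alpha^*>a$. Then $\tau\in I$ and
$\alpha^*-a\le Q_1^{C-A_0}\le a$. By~\eqref{dio}, at $\tau_1$ the offsets $-q^*$ and $\beta^*-p^*$ are at distance at
least $Q_1^{-C}$ from $\alpha^*\Z$. These distances change by at most $Q_1^{C-A_0}$, so the new slits are
disjoint and Lemma~\ref{step} applies. Thus $\tau_1$ is a node. Its circles have length
$\alpha^*\le Q^C\rho$.

\emph{The limit set.}
Iterating, we obtain a tree of nodes with scales $\rho_{k+1}=\rho_k^{2A}$. A node of generation $k$ has at least
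$\rho_k^{-\eps}/3$ children, which are $\rho_k^{1+\eps}/2$ apart, and all its descendants lie within $3\rho_k$ of
it. The limit of a branch lies in the intervals $I$ of all its nodes. At such a point there are sets of
arbitrarily small length met by every orbit. So there is no interval of periodic points, and the limit belongs to $Y$.

Divide a unit mass equally among the children at every step. An interval of length
$r\in(\rho_{k+1}^2,\rho_k^2]$ meets the descendants of at most one node of generation $k+1$. Its mass is therefore at most
$3\rho_k^\eps\le3r^{\eps/(4A)}$. By the mass distribution principle, $\dimH(Y\cap L)\ge\eps/(4A)$, as required.
\end{proof}

\end{document}
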